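\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\af}{\mathsf{a}}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}

\title{Free boundary minimal hypersurfaces close to a mean convex boundary}
\author{Claude}
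\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a compact boundary component of a Riemannian manifold of any dimension at least three, with mean curvature nonnegative and not identically zero. For every large $N$ we construct an embedded free boundary minimal hypersurface which consists of one copy of $\Gamma$ joined to the boundary by $N$ small half catenoids, and which converges to $\Gamma$ as $N\to\infty$. No symmetry or genericity is assumed, and the sign condition is necessary. We also find the leading term of the area deficit. As an application, the supremum of the normalized first Steklov eigenvalue in genus zero with $N$ boundary components is $8\pi-(16\pi+o(1))N^{-1}\log N$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Brief discussion of the results}

Kapouleas and Zou \cite{KZ} constructed free boundary minimal surfaces of genus zero in $\B^3$ which lie close to $\Sph^2$. Their surfaces desingularize stacks of catenoidal annuli. They have $km$ boundary components, with $k$ large and $m$ large in terms of $k$, and a symmetry group of order $4m$. Karpukhin and Stern \cite{KS} proved that the genus zero maximizers of the normalized first Steklov eigenvalue \cite{FS,KKMS} also converge to $\Sph^2$. The first approach needs a rotationally symmetric background, and the second is specific to surfaces in balls. Karpukhin and Stern asked whether the boundary of every smooth convex domain in $\R^{n+1}$ is a varifold limit of free boundary minimal hypersurfaces (FBMH) \cite[Open Question 7]{KS}. In this article we show that it is, and that mean convexity is the condition which decides the matter.

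The first step is local. We perturb a half catenoid to a minimal \emph{neck} with prescribed outer boundary and prescribed center. The neck may fail to meet the boundary orthogonally, and the failure is measured by one vector.

In the second step we attach an \emph{initial hypersurface} to every sufficiently separated configuration of $N$ points, by minimizing area among graphs completed by necks at these points. Two obstacles keep the graph at the correct distance from the boundary, however badly the points are distributed.

In the third step we show that area grows quadratically away from the minimizer. This holds even if the boundary contains an unstable minimal region, because the height of the graph is a positive supersolution of the linearized problem.

In the fourth step we estimate the area gained by inserting one more neck. In the last step we \emph{maximize} the area over all configurations. At a maximum no neck can profitably be moved to the highest point of the graph. This forces the necks apart and keeps the graph off the obstacles, and then the free boundary condition holds. The outcome is as follows.

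\begin{theorem}[Theorem \ref{thm} and Proposition \ref{converse}]\label{thmA}
Let $\Gamma$ be a compact connected boundary component of a smooth Riemannian manifold of dimension $n+1\ge3$. Suppose that its mean curvature satisfies $H\ge0$ and $H\not\equiv0$. Then for every large $N$ there is an embedded FBMH $\Sigma_N$ diffeomorphic to $\Gamma$ with $N$ disjoint balls removed. As $N\to\infty$, $\Sigma_N$ converges to $\Gamma$ as a varifold, it is asymptotically a half catenoid near each boundary component, and its boundary measure converges to $H\,dA$. Conversely, if $\Gamma$ is a varifold limit of FBMH, then $H\ge0$.
\end{theorem}

In particular a boundary component of a bounded smooth domain in $\R^{n+1}$ is such a limit if and only if $H\ge0$ on it. The assumption $H\not\equiv0$ cannot be dropped in general: in a product collar the height is harmonic on a minimal hypersurface, so the collar contains no FBMH with nonempty boundary on $\Gamma$. We do not treat minimal $\Gamma$, nor the higher codimension part of \cite[Open Question 7]{KS}. Our construction is different from that of \cite{KZ} and does not aim to reproduce their particular surfaces.

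Let $\sigma^*(N)$ be the supremum of the first nonzero Steklov eigenvalue times the boundary length, over surfaces of genus zero with $N$ boundary components. It tends to $8\pi$ \cite{GL}. Karpukhin and Stern showed that the deficit is comparable to $N^{-1}\log N$ and asked for the constant \cite[Open Question 2]{KS}. Chen and Osting \cite{CO} recently predicted its value by a formal computation. Our area estimate proves their prediction for the constant.

\begin{cor}\label{corA}
$\displaystyle\lim_{N\to\infty}\frac{N}{\log N}\bigl(8\pi-\sigma^*(N)\bigr)=16\pi$.
\end{cor}

The closest constructions in spirit are doublings, where two sheets are joined by many catenoidal necks \cite{KM}. Chu and Stern \cite{CS} introduced the idea of placing the necks of a doubling by optimizing an interaction energy, and so doubled index one minimal surfaces in generic three-manifolds. We optimize the area itself, and this is why we need no nondegeneracy of the optimal configuration. The third step adapts the Picone identity argument of Brezis and Oswald \cite{BO}. Separating optimal points by relocating one of them is familiar for Coulomb gases, where it goes back to an argument of Lieb (see \cite{RS}).

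\subsection*{General notation and conventions}

Throughout $n\ge2$, and $(\Mc^{n+1},g)$ and $\Gamma$ are as in Theorem \ref{thmA}. We normalize $H$ so that $H=n$ for the unit ball. An FBMH is a compact embedded minimal hypersurface $\Sigma$ with $\Sigma\cap\partial\Mc=\partial\Sigma$ which meets $\partial\Mc$ orthogonally. We fix $\alpha\in(0,1)$, put $\omega:=|\Sph^{n-1}|$, and define $\tau=\tau_N$ and, for $n\ge3$, $T$ by
\begin{equation}\label{tau}
N\omega\tau^{n-1}=\int_\Gamma H\,dA_g,\qquad T:=\int_1^\infty(s^{2n-2}-1)^{-1/2}ds .
\end{equation}

\begin{notation}[The rescaled collar]
Unless we refer to the \emph{original metric} $g$, we work in the metric $\tau^{-2}g$. The mean curvature of $\Gamma$ is then $f:=\tau H$, we have $\int_\Gamma f=\omega N$, and $|\Gamma|$ is comparable to $N/\tau$. We use Fermi coordinates $(x,z)$, where $z$ is the distance from $\Gamma$. We identify geodesic balls $B_r(p)\subset\Gamma$ with $B_r\subset\R^n$ by normal coordinates. Averages over $\partial B_r$ use the round measure.
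\end{notation}

Let $\af(\xi):=\sqrt{1+|\xi|^2}$. The graph of $u$ has area $\int\Lambda(x,u,\nabla u)$, where $\Lambda=J(x,z)\sqrt{1+|\xi|_z^2}$. Here $|\cdot|_z$ is the norm of the slice at height $z$, and $J=1-fz-\frac12\tau^2Vz^2+O(\tau^3z^3)$ for a fixed smooth function $V$ on $\Gamma$. We modify the square root for $|\xi|_z\ge2$ so that $\Lambda_{\xi\xi}$ is bounded and uniformly positive. All graphs we finally use have slope less than $1$. For $|\xi|\le1$,
\begin{equation}\label{structure}
\begin{gathered}
\Lambda_\xi=A\xi\text{ with $A$ symmetric},\qquad A,\ \Lambda_{\xi\xi}=\mathrm{Id}+O(|\xi|^2+\tau z),\qquad\Lambda_{\xi z}=O(\tau|\xi|),\\
\Lambda_z=-f-\tau^2Vz+O(\tau^3z^2+\tau|\xi|^2),\qquad\Lambda_{zz}=-\tau^2V+O(\tau^3z+\tau^2|\xi|^2).
\end{gathered}
\end{equation}
We write $\Ec(u):=-\operatorname{div}\Lambda_\xi+\Lambda_z$ for the Euler--Lagrange operator.

\begin{notation}[The constants]\label{constants}
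We use constants $K\ge2$, $\theta\in(0,1/(100K)]$, $\kappa\in(0,1/4]$, and a separation distance $L$. We define heights $\ell,\ell'$ and a function $E$ as follows.
\begin{itemize}
\item If $n=2$: $\ell:=\log(1/\tau)$, $L:=\tau^{-\theta}$, $\ell':=\log L=\theta\ell$, and $E(r):=\log r$.
\item If $n\ge3$: $K:=2$, $\ell:=\ell':=T$, $E(r):=1$, and $L$ is a free large parameter with $L\le\tau^{-1/(4n+4)}$.
\end{itemize}
We put $I:=[\kappa/4,8K]$ and $r_1:=\tau^{-1/(2n+2)}\ge L^2$. The constants $K,\theta,\kappa$ are fixed in Proposition \ref{inactive}. After them we choose, in this order, $\delta$ small, $R$ large, and $\varepsilon\le R^{-n-1}$ small. Then $L$ is taken large, which forces $N$ to be large.

Numbered constants $C_0,c_0,C_1,\dots$ depend only on $(\Mc,g,\Gamma)$. Constants $C,c$ may also depend on $K,\theta,\kappa$, but on nothing else. We write $o(1)$ for quantities which tend to zero as $L\to\infty$ with the earlier constants fixed, uniformly in $N$ and in the configuration. Note that $\tau\ell L^n=o(1)$.
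\end{notation}

\section{The Necks}

\subsection*{The half catenoids}

The half catenoid of waist radius $\lambda$ is the graph of
\[
c_\lambda(r):=\lambda\int_1^{r/\lambda}(s^{2n-2}-1)^{-1/2}ds,\qquad r=|x|\ge\lambda .
\]
Its flux $\int_{\partial B_r}c_\lambda'/\af(\nabla c_\lambda)$ is $\omega\lambda^{n-1}$. Its area over $B_t$, minus $|B_t|$, is
\[
\Ac_t(\lambda)=\frac\omega n\Bigl(t\sqrt{t^{2n-2}-\lambda^{2n-2}}-t^n+\lambda^{n-1}c_\lambda(t)\Bigr).
\]
If $n=2$, then $c_\lambda(r)=\lambda\log(2r/\lambda)+O(r^{-2})$. If $n\ge3$ we put
\[
G_\lambda(r):=\frac{\lambda^{n-1}r^{2-n}}{n-2},\qquad\Psi(m):=\frac{\omega T}{n}\Bigl(\frac mT\Bigr)^n .
\]
Then $T\lambda-c_\lambda\ge G_\lambda$, and as $t\to\infty$
\begin{equation}\label{tails}
T\lambda-c_\lambda(t)\sim G_\lambda(t),\qquad\Psi(T\lambda)-\Ac_t(\lambda)\sim\tfrac12\omega\lambda^{n-1}G_\lambda(t).
\end{equation}

As $R$ is large, $h=c_\lambda(R)$ has positive derivative in $\lambda\in I$. Let $W(h)$ be the area of the corresponding half catenoid over $B_R$, so that $W'(h)=\omega\lambda^{n-1}$. The ratio $W'(h)/h=\omega\lambda^{n-2}/c_1(R/\lambda)$ is increasing. Hence $W(h')-W(h)-W'(h)(h'-h)\ge W'(h)(h'-h)^2/2h$, that is,
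\begin{equation}\label{hidden}
\int_0^1(1-t)\,W''\bigl(h+t(h'-h)\bigr)\,dt\ge\frac{W'(h)}{2h}.
\end{equation}

\subsection*{The perturbed necks}

\begin{definition}[Necks]\label{defneck}
A \emph{neck} with center $p\in\Gamma$ and trace $\varphi\in C^{2,\alpha}(\partial B_R)$ is a minimal hypersurface diffeomorphic to $\Sph^{n-1}\times[0,1]$, with unit normal $\nu$, bounded by the graph of $\varphi$ and by the boundary of a domain $U\subset B_R(p)$, such that
\[
\int_U\exp_p^{-1}dA=0,\qquad\langle\nu,\partial_z\rangle=\mm\cdot\exp_p^{-1}\quad\text{on }\partial U
\]
for some $\mm\in T_p\Gamma$. We write $\bar\varphi:=\avg\varphi$ and define the compact convex set
\[
\Tc:=\{\varphi:\ c_{\kappa/4}(R)\le\bar\varphi\le c_{8K}(R),\ \|\varphi-\bar\varphi\|_{C^{2,1}}\le\varepsilon\}\subset C^{2,\alpha}(\partial B_R).
\]
\end{definition}

If $U$ varies, the contribution of $\partial U$ to the first variation of area is
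\begin{equation}\label{firstvar}
\pm\,\mm\cdot\frac d{dt}\int_{U_t}\exp_p^{-1}dA .
\end{equation}
So necks are the critical points of area with given trace and center, and $\pm\mm$ is the Lagrange multiplier.

\begin{lemma}[Existence and convexity]\label{neck}
For $p\in\Gamma$ and $\varphi$ in a $C^{2,\alpha}$ neighborhood of $\Tc$ there is a neck $S_p(\varphi)$ with center $p$ and trace $\varphi$. It is unique in a fixed $C^{2,\alpha}$ neighborhood of the half catenoids, and it depends smoothly on $p$, $\varphi$ and the ambient metric. Its area $e_p(\varphi)$ satisfies
\[
d^2e_p(\varphi)(w,w)\ge(1-\delta)\,W''(\bar\varphi)\avg w^2\qquad(\varphi\in\Tc).
\]
The same holds in the Euclidean half-space, where we write $e$ for $e_p$.
\end{lemma}

\begin{proof}
The ambient metric converges smoothly to the Euclidean one on bounded sets as $\tau\to0$, uniformly in $p$. We write nearby hypersurfaces as graphs over the half catenoid along a rotationally symmetric transverse vector field, horizontal at the waist and vertical near $r=R$. The linearized problem is the Jacobi equation with Dirichlet data at $r=R$ and Neumann data at the waist, with the $n$ additional unknowns $\mm$ and the $n$ equations for the center. It is Fredholm of index zero.

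We expand in spherical harmonics. At the waist the homogeneous condition is Dirichlet in degree $k=1$ and Neumann in all other degrees. Let $\phi_k$ be the radial profile of the Jacobi field satisfying it, and let $w_k:=\af(\nabla c_\lambda)\phi_k$ be the corresponding vertical displacement. Dilation and tilting give $w_0=\partial_\lambda c_\lambda$ and $w_1=r+c_\lambda c_\lambda'$. Horizontal translation gives the positive profile $r^{1-n}$ in degree one, which satisfies the Neumann condition.

By Sturm comparison, for $k\ge2$ we may take $\phi_k>0$, and then $r^{n-1}\phi_2$ and $\phi_k/\phi_2$ are nondecreasing. The solutions in degree two behave like $r^2$ and $r^{-n}$ at infinity, so $\phi_2$ grows like $r^2$. Therefore, for large $R$, we have $w_k(R)>0$ for all $k$, and $w_k'(R)/w_k(R)\ge1/(2R)$ for $k\ge1$. In particular the linearized problem is injective. The implicit function theorem now gives $S_p(\varphi)$.

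By \eqref{firstvar}, $de_p(\varphi)$ is given by the flux density of the neck along $\partial B_R$. So at a constant $h=c_\lambda(R)$ the form $d^2e(h)$ is diagonal with respect to $\avg w^2$, with eigenvalues
\[
\omega R^{n-1}\bigl(1+c_\lambda'(R)^2\bigr)^{-3/2}\,w_k'(R)/w_k(R).
\]
For $k=0$ this is $W''(h)$, which is positive and bounded, and is $O(1/\log R)$ if $n=2$. For $k\ge1$ it is at least $\omega R^{n-2}/4\ge W''(h)$, and it grows linearly in $k$. Thus $d^2e(h)(w,w)\ge W''(h)\avg w^2$, and $d^2e(h)$ is coercive on $H^{1/2}(\partial B_R)$.

Finally, $d^2e_p(\varphi)(w,w)$ is the Hessian of the Lagrange function evaluated on the linearized solution with trace $w$. The linearized problem is also an isomorphism in its weak $H^1$ formulation, and its coefficients depend continuously on the neck and the metric. So $d^2e_p(\varphi)$ is continuous in norm as a form on $H^{1/2}$. For small $\varepsilon$ and $\tau$ it is therefore at least $(1-\delta)\,d^2e(\bar\varphi)$.
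\end{proof}

\section{The Initial Hypersurfaces}

\subsection*{The construction}

\begin{definition}[Configurations and minimizers]
A \emph{configuration} is a tuple $\pp=(p_j)$ of $N$ or $N-1$ points of $\Gamma$ at mutual distances at least $L$. Let $\rho=\rho_\pp$ be the distance from $\pp$, and put $\hat\rho:=\min(\rho,L)$ and $\Omega=\Omega_\pp:=\{\rho\ge R\}$. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,1/8]$ and $\chi=1$ on $[1/4,\infty)$, and put $\psi=\psi_\pp:=\kappa\ell'\chi(\rho/L)$. We define
\begin{gather*}
\Kc_\pp:=\{u\in H^1(\Omega):\ \psi\le u\le K\ell,\ \ u|_{\partial B_R(p_j)}\in\Tc\text{ for all }j\},\\
\Fc_\pp(u):=\int_\Omega\Lambda(x,u,\nabla u)+\sum_je_{p_j}\bigl(u|_{\partial B_R(p_j)}\bigr),\qquad F(\pp):=\min_{\Kc_\pp}\Fc_\pp .
\end{gather*}
The \emph{initial hypersurface} of a minimizer $u$ is the union of its graph and the necks with its traces. We write $h_j=c_{\lambda_j}(R)$ for the average of $u$ on $\partial B_R(p_j)$, and $M:=\max u$.
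\end{definition}

Configurations exist because $NL^n=o(|\Gamma|)$. The class $\Kc_\pp$ contains $c_1(\hat\rho)$, and the minimum is attained by the direct method. Given its traces, a minimizer solves a scalar, uniformly elliptic double obstacle problem with smooth, separated obstacles. By the standard regularity theory \cite{KSt,LU}, $u$ has H\"older continuous gradient up to the boundary, it lies in $W^{2,q}_{loc}$ for all finite $q$, and
\begin{equation}\label{EL}
\Ec(u)=\nu_--\nu_+,\qquad0\le\nu_-\le C\ell'L^{-2}\,1_{\{u=\psi\}},\qquad0\le\nu_+\le C\tau\,1_{\{u=K\ell\}} .
\end{equation}
In the rest of this section and in the next, $u$ is any minimizer for any configuration.

\subsection*{Barriers and the shape of the necks}

Let $r$ be the distance from $p_j$ and let $\mu\in I$. In the Euclidean metric the functions
\[
b^\pm=c_\mu(r)\mp r^{1-n}+\text{const}
\]
satisfy $\pm\Ec(b^\pm)\ge\frac12r^{-n-1}$ for $r\ge R$. For $r\le r_1$ and heights $O(\ell)$, the actual metric changes this by $O(\tau\ell)$, while $r^{-n-1}\ge\tau^{1/2}$. So the signs persist.

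We slide vertically and use \eqref{EL} with Bony's maximum principle. This gives the following on any subdomain of $\Omega\cap B_{r_1}(p_j)$. If $b^+\ge\psi$, and $b^+\ge u$ on the boundary, then $b^+\ge u$. If $b^-\le K\ell$, and $b^-\le u$ on the boundary, then $b^-\le u$.

\begin{lemma}[Estimates on the graph]\label{barriers}
\leavevmode
\begin{enumerate}
\item[(i)] $u\ge c_{\kappa/2}(r)-c_{\kappa/2}(R)+c_{\kappa/4}(R)-2R^{1-n}$ for $R\le r\le L/4$.
\item[(ii)] If $n=2$ and $\mu:=\max(7M/\ell,1/2)$, then $u\le h_j+2+c_\mu(r)-c_\mu(R)$ for $r\le r_1$. In particular $u\le8K\ell'$ on $\{\rho\le L\}$.
\item[(iii)] $cE(\hat\rho)\le u\le CE(\hat\rho)$ and $|\nabla u|\le CE(\hat\rho)/\hat\rho\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) let $b^-$ be the right side plus $r^{1-n}$. It is below every trace in $\Tc$ at $r=R$, and below $\kappa\ell'$ at $r=L/4$.

For (ii) let $b^+$ be the right side minus $1/r$. It exceeds $u$ at $r=R$, and it exceeds $M$ at $r=r_1=\tau^{-1/6}$. For $r\ge L/8$ it is at least $\ell'/3$, so it exceeds $\psi$ and the traces on the other necks.

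The bounds on $u$ in (iii) follow from (i), (ii) and the obstacles. For the gradient we apply the interior and boundary estimates for \eqref{EL} to $u/E(\hat\rho)$, on balls of radius comparable to $\hat\rho$ rescaled to unit size. The structure constants and the right side are then bounded independently of $R$. So are the boundary data, because $\varepsilon\le R^{-3}$. The last inequality holds because $R$ is large.
\end{proof}

\begin{prop}[The shape of the necks]\label{shape}
On every fixed annulus $B_t(p_j)\setminus B_R(p_j)$ we have $\|u-c_{\lambda_j}\|_{C^3}=o(1)$, and $\lambda_j$ stays in a compact subset of the interior of $I$. The initial hypersurface is smooth and minimal across $\partial B_R(p_j)$.
\end{prop}

\begin{proof}
Consider any sequence with $L\to\infty$. Along a subsequence $u$ converges near $p_j$, locally in $C^1$, to a solution $u_\infty$ of the minimal surface equation on $\R^n\setminus B_R$. The traces converge in $C^{2,\alpha}$.

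Let $\eta$ be a compactly supported cutoff equal to $1$ near $\partial B_R$. Let $v\ge0$ be $C^1$ with trace in $\Tc$, and with $v\le2T$ on the support of $\eta$ if $n\ge3$. Then $u+t\eta^2(v-u)\in\Kc_\pp$ for $0\le t\le1$. In the limit,
\begin{equation}\label{VI}
\int d\af(\nabla u_\infty)\cdot\nabla\bigl(\eta^2(v-u_\infty)\bigr)+de(u_\infty)(v-u_\infty)\ge0 .
\end{equation}

Since $\nabla u_\infty\to0$ at infinity, the classical expansion of a minimal end \cite{Sch} shows that $u_\infty$ is radial up to $O(r^{1-n})$. Take for $v$ a rotation of $u_\infty$, and put $w:=v-u_\infty$. By rotational invariance \eqref{VI} also holds with $v$ and $u_\infty$ exchanged. We add the two inequalities and use the convexity of $e$ to get
\[
\int\eta^2|\nabla w|^2\le C\int|\nabla\eta|^2w^2 .
\]
The right side tends to zero as $\eta$ exhausts the space. So $w=0$ and $u_\infty$ is radial.

Let $h$ be its trace and $q$ its flux. For $v=u_\infty+t$, inequality \eqref{VI} reads $t(W'(h)-q)\ge0$. If $h>c_{\kappa/4}(R)$ we may take $t<0$, so $q\ge W'(h)$. If $h=c_{\kappa/4}(R)$, then \ref{barriers}(i) gives $u_\infty>c_{\kappa/4}$ for large $r$, so $q>W'(h)$. In both cases $u_\infty$ is strictly increasing. If $n\ge3$ it follows that $u_\infty<2T<c_{8K}(R)$. If $n=2$, then \ref{barriers}(ii) gives $W'(h)\le q\le14\pi K$, so again $h<c_{8K}(R)$. Hence we may take $t>0$, which gives $q\le W'(h)$. We conclude that $u_\infty=c_\lambda$ with $\lambda$ in the interior of $I$.

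In particular $u$ avoids the obstacles on bounded sets, and it converges smoothly on compact subsets of $\{r>R\}$. Apply Lemma \ref{neck}, with $2R$ in place of $R$, to the trace of $u$ on $\partial B_{2R}$. The resulting neck converges smoothly to the half catenoid. So it consists of the graph of a function $u'$ over $B_{2R}\setminus B_R$ and, by uniqueness, of $S_{p_j}(u'|_{\partial B_R})$. The function $u'$ satisfies all the constraints. It is critical for the sum of $e_{p_j}$ and the area over this annulus, with the outer trace fixed. For small $\tau$ this sum is strictly convex on functions of slope at most $1$ with inner trace in $\Tc$, by Lemma \ref{neck}, \eqref{structure} and the Poincar\'e inequality. As $u$ minimizes it, $u=u'$.
\end{proof}

It follows that $de_{p_j}(u)w=\avg_{\partial B_R(p_j)}(q_jw)$ for a function $q_j=\omega\lambda_j^{n-1}+o(1)$, and that for Lipschitz $w$
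\begin{equation}\label{weak}
\int_\Omega(A\nabla u\cdot\nabla w+\Lambda_zw)+\sum_j\avg_{\partial B_R(p_j)}(q_jw)=\int_\Omega(\nu_--\nu_+)w .
\end{equation}
By \ref{barriers}(iii) we have $\int_\Omega|\Lambda_z+f|=o(N)$. So the choice $w=1$ gives the balancing formula
\begin{equation}\label{flux}
\omega\sum_j\lambda_j^{n-1}=\omega N+\int_\Omega(\nu_--\nu_+)+o(N).
\end{equation}

\subsection*{The highest and the lowest points}

\begin{lemma}[The highest point]\label{highest}
If $n=2$, then $M\ge\ell/8$. If $n\ge3$, then $M\ge T-o(1)$, $T\lambda_j\le M+o(1)$ for all $j$, and
\begin{equation}\label{dip}
M-u\ge\tfrac78G_{M/T}(\rho)-Cr_1^{2-n}.
\end{equation}
In all dimensions $\rho>L$ at every maximum point of $u$.
\end{lemma}

\begin{proof}
Proposition \ref{shape} gives $T\lambda_j\le M+o(1)$ if $n\ge3$. Together with \ref{barriers}(ii), it gives $\lambda_j\le\max(7M/\ell,1/2)+o(1)$ if $n=2$. Either $M=K\ell$, or $\nu_+=0$ and then some $\lambda_j\ge1-o(1)$ by \eqref{flux}. The lower bounds for $M$ follow.

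For \eqref{dip} put $\lambda:=M/T$ and $\mu^{n-1}:=\frac9{10}\lambda^{n-1}$. We use the barrier
\[
b^+=M-(T\mu-c_\mu(r))-r^{1-n}+Cr_1^{2-n},
\]
with $C$ chosen so that $b^+(r_1)\ge M$. It is increasing, and $b^+(R)\ge c_\lambda(R)+cR^{2-n}$ by \eqref{tails}. So it exceeds $\psi$, and it exceeds all the traces, which are at most $c_\lambda(R)+o(1)$. This proves \eqref{dip}. The last assertion follows from \eqref{dip} or \ref{barriers}(ii).
\end{proof}

\begin{lemma}[The lowest point]\label{lowest}
Suppose that $R\le s\le L/8$, $0<m<K\ell$, and $u\ge m$ on $\{\rho=s\}$. Then $u\ge c_0m$ on $\{\rho\ge s\}$.
\end{lemma}

\begin{proof}
Let $\tilde u:=\min(u,m)$ on $\{\rho\ge s\}$ and $\tilde u:=m$ on the rest of $\Gamma$. By \eqref{structure} and \eqref{EL}, weakly on $\Gamma$,
\[
-\operatorname{div}(A\nabla\tilde u)+C_0\tau|\nabla\tilde u|+C_0\tau^2\tilde u\ge f\,1_{\{\tilde u<m\}}\ge0 .
\]
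Testing with $m-\tilde u$ gives $\int f(m-\tilde u)\le C\tau^2m^2|\Gamma|$. So the mean of $H(1-\tilde u/m)$ is $o(1)$. Since $H\not\equiv0$, the mean of $\tilde u/m$ has a positive lower bound depending only on $H$. In the original metric $\tilde u$ is a nonnegative supersolution of an operator whose structure constants depend only on the geometry. The weak Harnack inequality \cite[Theorem 8.18]{GT} on the connected manifold $\Gamma$ completes the proof.
\end{proof}

\section{The Second Variation}

For Lipschitz functions $w$ on $\Omega$ we define, with $\beta_j:=W'(h_j)/h_j$,
\begin{gather*}
\|w\|_0^2:=\int_\Omega(|\nabla w|^2+\tau^2w^2),\qquad
\|w\|^2:=\|w\|_0^2+\int_\Omega\frac{\nu_+}uw^2+\sum_j\beta_j\avg_{\partial B_R(p_j)}w^2,\\
Q(w):=\|w\|^2-\tau^2\int_\Omega(1+V)w^2 .
\end{gather*}
For $R\le s\le L/4$, a function on $\{\rho\ge s\}$ extends across the balls $B_s(p_j)$, using the disjoint annuli $B_{2s}(p_j)\setminus B_s(p_j)$. Its Dirichlet energy and its norm $\|\cdot\|_0$ increase at most by a dimensional factor. We use this to transfer inequalities from $\Gamma$ to perforated domains.

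\begin{lemma}[Coercivity]\label{coercive}
$Q(w)\ge c\|w\|^2$ and $\int_\Omega u^{-2}|\nabla u|^2w^2\le C\|w\|^2$.
\end{lemma}

\begin{proof}
Put $\zeta:=w/u$. We test \eqref{weak} with $w^2/u$ and use
\[
A\nabla u\cdot\nabla(w^2/u)=A\nabla w\cdot\nabla w-u^2A\nabla\zeta\cdot\nabla\zeta,\qquad\zeta^2|\nabla u|^2\le2|\nabla w|^2+2u^2|\nabla\zeta|^2 .
\]
We have $q_j/u=(1+o(1))\beta_j$. The error term in $\Lambda_z$ contributes at most $C\tau\ell\int(\tau^2w^2+\zeta^2|\nabla u|^2)$. Discarding $\nu_-\ge0$ we obtain
\begin{equation}\label{picone}
P:=\int_\Omega\bigl(\tfrac12u^2|\nabla\zeta|^2+fu\zeta^2\bigr)\le Q(w)+C\delta\|w\|^2 .
\end{equation}
This proves the second assertion.

On $\Omega^*:=\{\rho\ge L/4\}$ we have $c\ell\le u\le C\ell$. The set $Z:=\Omega^*\cap\{H\ge\frac12\max H\}$ fills a definite fraction of $\Gamma$, because $NL^n=o(|\Gamma|)$. The Poincar\'e inequality on $\Gamma$ therefore gives
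\[
\tau^2\int_{\Omega^*}w^2\le C\ell^2\Bigl(\int_{\Omega^*}|\nabla\zeta|^2+\tau^2\int_Z\zeta^2\Bigr)\le CP,
\]
where we used $\tau^2\ell^2\le Cfu$ on $Z$. Integrating along rays from the $p_j$ gives $\int_\Omega w^2\le C\int_{\Omega^*}w^2+CL^2\int_\Omega|\nabla w|^2$. Hence
\[
\|w\|^2\le Q(w)+C\tau^2\int_\Omega w^2\le CQ(w)+C(\delta+\tau^2L^2)\|w\|^2 ,
\]
and the last term can be absorbed.
\end{proof}

\begin{prop}[Quadratic growth]\label{growth}
If $v\in\Kc_\pp$ and $|\nabla v|\le\delta$, then $\Fc_\pp(v)-\Fc_\pp(u)\ge\frac14Q(v-u)$. In particular the minimizer is unique.
\end{prop}

\begin{proof}
Put $w:=v-u$ and apply Taylor's formula along $u+tw$. By \eqref{weak} the linear term is $\int(\nu_--\nu_+)w$. This is at least $\int\nu_+w^2/u$, because $w\ge0$ where $u=\psi$, and $-u\le w\le0$ where $u=K\ell$. By Lemma \ref{neck} and \eqref{hidden}, the remainder from the $j$th neck is at least $\frac12(1-\delta)\beta_j\avg w^2$. By \eqref{structure}, the remainder from the graph is at least
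\[
\frac12\int_\Omega(|\nabla w|^2-\tau^2Vw^2)-C\delta\|w\|_0^2-C\tau\int_\Omega(|\nabla u|+|\nabla w|)\,|w|\,|\nabla w| .
\]
The last term is at most $C\tau\ell\|w\|^2$ in size, by Lemma \ref{coercive}. We add these estimates and use Lemma \ref{coercive} again.
\end{proof}

The constant in Lemma \ref{coercive} depends on $K,\theta,\kappa$. For $n=2$ we need a pointwise estimate which does not, and we need to be able to omit one neck.

\begin{lemma}[Localization when $n=2$]\label{local}
Let $n=2$.
\begin{enumerate}
\item[(i)] If $|\nabla w|\le1$, then $\sup w^2\le C_0(1+\ell\,Q(w))$.
\item[(ii)] Let $Q'$ and $\|\cdot\|'$ be obtained from $Q$ and $\|\cdot\|$ by deleting the term of one point of $\pp$. Then $Q'(w)\ge c\|w\|'^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be any point of $\Omega$ in case (i), where we put $Q'=Q$ and $\|\cdot\|'=\|\cdot\|$. In case (ii) let $x$ be the deleted point. Let $c\le\frac12$ be as in Lemma \ref{coercive}, and let $\tilde r$ be the distance from $x$ in the original metric.

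In that metric $\|\cdot\|_0$ is the $H^1$ norm, and Hardy's inequality bounds the integral of $w^2/(\tilde r\log\tilde r)^2$ near $x$ by $C_0\|w\|_0^2$. Take $\vartheta:\Gamma\to[0,\pi/2]$ to be a slowly varying function of $\log\log(1/\tilde r)$, equal to $0$ near $x$ and to $\pi/2$ outside a small ball. It can be chosen independently of $N$ so that
\[
\int_\Omega\bigl(|\nabla\vartheta|^2+\tau^2|1+V|\cos^2\vartheta\bigr)w^2\le\tfrac c2\|w\|_0^2 .
\]
For large $N$ we have $\vartheta=0$ on $B_{2R}(x)$. Therefore
\begin{align*}
Q'(w)&=Q'(w\cos\vartheta)+Q(w\sin\vartheta)-\int_\Omega|\nabla\vartheta|^2w^2\\
&\ge\|w\cos\vartheta\|'^2+c\|w\sin\vartheta\|'^2-\tfrac c2\|w\|_0^2\ \ge\ \tfrac12\|w\cos\vartheta\|_0^2+\tfrac c2\|w\|'^2 .
\end{align*}
This gives (ii). For (i), apply to the extension of $w\cos\vartheta$ the standard inequality $\int_{B_1(x)}\phi^2\le C_0\ell\int_\Gamma(|\nabla\phi|^2+\tau^2\phi^2)$, and use $|\nabla w|\le1$.
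\end{proof}

\section{The Insertion of a Neck}

In this section $\pp$ has $N-1$ points, $u$ is its minimizer, $M=\max u$, and $x^*$ is a maximum point of $u$. Given $x$ with $\rho_\pp(x)\ge L$, we put $\pp':=\pp\cup\{x\}$. We denote its minimizer by $v$, the size of its neck at $x$ by $\lambda_x$, and the gain in area by
\[
\Dc(x):=F(\pp')-F(\pp).
\]
By Lemma \ref{highest} we may take $x=x^*$. We extend $v$ by zero to $B_R(x)$. Note that $\psi_\pp=\kappa\ell'$ on $B_{L/4}(x)$, and $\psi_\pp=\psi_{\pp'}$ elsewhere. Replacing a function by its maximum with a constant on this ball increases the area of its graph by at most $C\tau\ell L^n=o(1)$.

\subsection*{The case $n=2$}

\begin{lemma}\label{insert2}
Let $n=2$ and $\tilde v:=\max(v,\psi_\pp)$. Then
\[
\sup_{\Omega_\pp}(\tilde v-u)^2\le C_1\ell\,\Dc(x)+o(\ell^2),\qquad\Dc(x)\le2\pi\lambda_xu(x)+o(\ell).
\]
\end{lemma}

\begin{proof}
Since $\ell'\to\infty$, we have $v<\psi_\pp$ near $\partial B_R(x)$. So $\tilde v\in\Kc_\pp$, $|\nabla\tilde v|\le\delta$, and $\Fc_\pp(\tilde v)\le F(\pp')+CR^2$. Proposition \ref{growth} gives $Q(\tilde v-u)\le4\Dc(x)+CR^2$. Now \ref{local}(i) gives the first inequality.

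For the second we repeat the expansion in the proof of Proposition \ref{growth}. This time we expand about $v$, in the direction $w:=u-v$ on $\Omega_{\pp'}$, and we leave out the neck at $x$. This is legitimate because $\psi_{\pp'}\le u\le K\ell$ and the traces of $u$ at the other necks lie in $\Tc$. With the forms of $v$, and the term of $x$ deleted in $Q'$, we get
\[
F(\pp)-F(\pp')\ge-e_x(v)-de_x(v)w+\tfrac12Q'(w)-C\delta\|w\|'^2-C\tau\ell\|w\|^2 .
\]
Here $\|w\|^2\le\|w\|'^2+C\ell^2$. By \ref{local}(ii) it follows that $\Dc(x)\le de_x(v)w+CR^2$. Finally $de_x(v)w\le(2\pi\lambda_x+o(1))(u(x)+R)$.
\end{proof}

\subsection*{The case $n\ge3$}

\begin{lemma}\label{insert3}
Let $n\ge3$.
\begin{enumerate}
\item[(i)] $\Dc(x)\le\Psi(u(x))+o(1)$.
\item[(ii)] $|\max(v,\psi_\pp)-u|=o(1)$ on $\{\rho_{\pp'}\ge L/8\}$.
\item[(iii)] If $u(x)\ge T/2$, then $T\lambda_x=u(x)+o(1)$ and $\Dc(x)\ge\Psi(u(x))-o(1)$.
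\item[(iv)] If $L$ is large and fixed, then $\liminf_{N\to\infty}\bigl(\Dc(x^*)-\Psi(M)\bigr)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i)--(iii) consider a sequence with $L\to\infty$, $u(x)\to m\in[\kappa T,2T]$ and $\lambda_x\to\lambda$. By \ref{barriers}(iii) and \ref{shape}, $u\to m$ and $v\to c_\lambda$ locally in $C^1$ near $x$. Fix a large radius $t$.

Choose $\mu$ with $c_\mu(t)=m$. Replace $u$ by $c_\mu$ on $B_t(x)\setminus B_R(x)$, and interpolate between $m$ and $u$ on $B_{t+1}(x)\setminus B_t(x)$. The result lies in $\Kc_{\pp'}$, so $\Dc(x)\le\Ac_t(\mu)+o(1)$. Letting $t\to\infty$ proves (i).

Next put $\tilde v:=\max\bigl(v,\psi_\pp,c_\lambda(t)1_{B_{t+1}(x)}\bigr)$. Then $\tilde v\in\Kc_\pp$, $|\nabla\tilde v|\le\delta$, and $\Fc_\pp(\tilde v)\le F(\pp')-\Ac_t(\lambda)+o(1)$. By Proposition \ref{growth}, Lemma \ref{coercive} and the Sobolev inequality,
\begin{equation}\label{sobolev}
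c\,\|\tilde v-u\|^2_{L^{2n/(n-2)}}\le\Dc(x)-\Ac_t(\lambda)+o(1)\le C .
\end{equation}
This implies (ii), because $|\nabla(\tilde v-u)|\le C/L$ on $\{\rho_{\pp'}\ge L/16\}$. Restricted to $B_t(x)$, it gives $|\max(c_\lambda(t),\kappa T)-m|\le Ct^{1-n/2}$. If $m\ge T/2$, we let $t\to\infty$ and conclude that $T\lambda=m$. The first inequality in \eqref{sobolev} then completes (iii).

For (iv) fix $L$, let $N\to\infty$, and take $x=x^*$. By \eqref{dip}, $\rho_\pp(x^*)\to\infty$. By the strong maximum principle $u-M\to0$ locally in $C^1$ near $x^*$. By (ii), $v$ stays strictly above its lower obstacle on every fixed ball about $x^*$. The proof of Proposition \ref{shape} therefore applies, and shows that $v$ subconverges locally to some $c_\lambda$. The proof of (iii) now applies with errors which tend to zero as $N\to\infty$.
\end{proof}

\begin{lemma}[Necks repel]\label{repel}
Let $n\ge3$, let $L$ be large, and let $N$ be large in terms of $L$. If $\rho_\pp(x)=L$, then $\Dc(x)<\Dc(x^*)$.
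\end{lemma}

\begin{proof}
Suppose that for some large $L$ this fails along a sequence $N\to\infty$. We pass to a subsequence along which $M\to T\lambda$ and $u\to u_\infty$, locally in $C^1$ on $B_{L-R}(x)$. Put $y:=T\lambda-u_\infty\ge0$ and $y_0:=y(0)$. By \ref{insert3}(iv), \ref{insert3}(i) and \eqref{dip},
\begin{equation}\label{contra}
\liminf\Dc(x)\ge\Psi(T\lambda),\qquad y_0=o(1),\qquad y_0\ge\tfrac78G_\lambda(L).
\end{equation}
Fix $\gamma>0$ with $(1-2\gamma)^{2-n}=3/2$, and let $s:=(1-2\gamma)L$.

The functions $y(L\,\cdot)$ are locally uniformly Lipschitz in the unit ball. Any limit of them as $L\to\infty$ is nonnegative, vanishes at the origin, and is harmonic wherever it is less than $T/2$. So it vanishes identically. Hence $y=o(1)$ on $B_{(1-\gamma)L}$, and $u_\infty$ solves the minimal surface equation there. By the Harnack and Schauder estimates, $w:=u_\infty-u_\infty(0)$ satisfies on $B_s$
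\[
|\nabla^kw|\le Cy_0L^{-k}\quad(0\le k\le3),\qquad|\Delta w|\le Cy_0^3L^{-4}.
\]
In particular $|\avg_{\partial B_s}w|\le Cy_0^3L^{-2}$.

Choose $\mu$ with $c_\mu(s)=u_\infty(0)$, so that $\mu=\lambda+o(1)$. We test $F(\pp')$ with the function equal to $c_\mu+w$ on $B_s\setminus B_R$, which interpolates from $u_\infty$ to $u$ on $B_{s+1}\setminus B_s$ and equals $u$ elsewhere. It is admissible, since $\kappa T<c_\mu+w\le u_\infty$ and its trace lies in $\Tc$. Thus
\[
\limsup\Dc(x)\le e(c_\mu(R)+w)-|B_R|+\int_{B_s\setminus B_R}\bigl(\af(\nabla c_\mu+\nabla w)-\af(\nabla w)\bigr).
\]
Taylor's formula gives
\begin{align*}
e(c_\mu(R)+w)&\le W(c_\mu(R))+\omega\mu^{n-1}\avg_{\partial B_R}w+C(R)y_0^2L^{-2},\\
\af(\xi+\xi')-\af(\xi')&\le\af(\xi)-1+d\af(\xi)\xi'+C|\xi|(|\xi|+|\xi'|)|\xi'|^2 .
\end{align*}
After integration the linear terms add up to $\omega\mu^{n-1}\avg_{\partial B_s}w$. Since $|\nabla c_\mu|\le Cr^{1-n}$, we obtain
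\[
\limsup\Dc(x)\le\Ac_s(\mu)+C(R)y_0^2L^{-2}.
\]
By \eqref{tails} we have $T\mu=T\lambda-y_0+(1+o(1))G_\lambda(s)$. As $\Psi'(T\lambda)=\omega\lambda^{n-1}$, a second use of \eqref{tails} gives
\[
\limsup\Dc(x)-\Psi(T\lambda)\le\omega\lambda^{n-1}\bigl(\tfrac12G_\lambda(s)-y_0\bigr)+o\bigl(G_\lambda(s)+y_0\bigr).
\]
But $\frac12G_\lambda(s)=\frac34G_\lambda(L)\le\frac67y_0$. So the right side is negative for large $L$, which contradicts \eqref{contra}.
\end{proof}

\section{The Main Results}

\subsection*{The maximizing configurations}

We compare nearby configurations by diffeomorphisms of $\Gamma$, close to the identity, which match normal coordinates on the balls $B_R(p_j)$. Transporting a minimizer, and taking its maximum with the new lower obstacle, shows that $F$ is upper semicontinuous. So $F$ attains its maximum on the compact space of configurations of $N$ points. Let $\pp'$ be a maximizer and let $v$ be its minimizer. If $n\ge3$ we assume that $N$ is large in terms of $L$.

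\begin{prop}[The constraints are inactive]\label{inactive}
The constants $K,\theta,\kappa$ can be chosen, depending only on $(\Mc,g,\Gamma)$, so that the points of $\pp'$ are at mutual distances greater than $L$, and $\psi_{\pp'}<v<K\ell$. If $n\ge3$, then moreover $\max v=T+o(1)$ and $\lambda_x=1+o(1)$ for all $x\in\pp'$.
\end{prop}

\begin{proof}
For each $x\in\pp'$ we apply the previous section to $\pp=\pp'\setminus\{x\}$, and we write $u_x,M_x$ for $u,M$. By maximality,
\[
\Dc(x)\ge\Dc(x^*).
\]

Suppose first that $n\ge3$. Lemma \ref{repel} gives the strict separation. Lemmas \ref{highest} and \ref{insert3}(i),(iii) give $u_x(x)=M_x+o(1)$, and then $T\lambda_x=M_x+o(1)\ge T-o(1)$. So $v\ge T/2$ on $\{\rho_{\pp'}=R\}$. By Lemma \ref{lowest}, $v>\psi_{\pp'}$ provided $\kappa<c_0/2$. Then $\nu_-=0$, and \eqref{flux} provides an $x$ with $\lambda_x\le1+o(1)$. For this $x$ we apply \ref{insert3}(ii) at a maximum point of $v$ and get $\max v\le M_x+o(1)\le T+o(1)$. The remaining assertions follow from Lemma \ref{highest}.

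Suppose now that $n=2$. We have $\kappa\ell'\le\ell/16\le M_x/2$. So the first inequality of Lemma \ref{insert2}, for the insertion at $x^*$ and evaluated at $x^*$, gives $M_x^2/4\le C_1\ell\,\Dc(x^*)+o(\ell^2)$. We combine it with the second inequality for the insertion at $x$:
\begin{equation}\label{key}
(\ell/8)^2\le M_x^2\le C_2\,\ell\,\lambda_x\,u_x(x).
\end{equation}
If another point were at distance $L$ from $x$, then $u_x(x)\le8K\theta\ell$ by \ref{barriers}(ii). Since $\lambda_x\le8K$, this contradicts \eqref{key} provided $4096\,C_2K^2\theta<1$.

Since $u_x(x)\le M_x$, inequality \eqref{key} also gives $M_x\le C_2\ell\lambda_x$, and so $\lambda_x\ge1/(8C_2)$. On $B_{L/8}(x)\setminus B_R(x)$ the function $v$ avoids both obstacles, by Lemma \ref{barriers}. Its flux through each circle there is therefore $2\pi\lambda_x+o(1)$. With \ref{barriers}(iii) this gives
\[
\frac d{dr}\avg_{\partial B_r(x)}v=\frac{\lambda_x+o(1)}r+O(r^{-3}\log^3r).
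\]
So the average of $v$ on $\partial B_{L/16}(x)$ is $(\lambda_x+o(1))\ell'$. By the Harnack inequality, $v\ge\ell'/C_3$ on $\{\rho_{\pp'}=L/16\}$. By Lemma \ref{lowest}, $v>\psi_{\pp'}$ provided $\kappa<c_0/C_3$.

Now \eqref{flux} provides an $x$ with $\lambda_x\le2$. For this $x$ we have $M_x\le2C_2\ell$. Lemma \ref{insert2} then gives $\Dc(x)\le8\pi C_2\ell+o(\ell)$, and hence $\max v\le C_4\ell$. The numbered constants do not depend on $K,\theta,\kappa$. We may therefore choose first $K>C_4$, and then $\theta$ and $\kappa$ as required above.
\end{proof}

\begin{prop}[The free boundary condition]\label{balanced}
The initial hypersurface of $\pp'$ is an FBMH.
\end{prop}

\begin{proof}
By Propositions \ref{shape} and \ref{inactive} it is smooth, embedded and minimal, and it meets $\partial\Mc$ exactly along its boundary. We must show that the multipliers $\mm_j$ of its necks vanish.

Let $\pp_t$ be any smooth path through $\pp'=(p_j)$. It consists of configurations for small $|t|$. Let $\Phi_t$ be a smooth family of diffeomorphisms as above, and put $\mathcal G(t,w):=\Fc_{\pp_t}(w\circ\Phi_t^{-1})$. Let $v_t$ be the pullback of the minimizer for $\pp_t$. The $v_t$ are precompact in $C^1$, and their traces are precompact in $C^{2,\alpha}$. Any limit as $t\to0$ is admissible and has area at most $F(\pp')$. So $v_t\to v$ by uniqueness. As $v$ avoids the obstacles, $v_t\in\Kc_{\pp'}$ for small $|t|$. Hence
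\[
0\ge F(\pp_t)-F(\pp')\ge\mathcal G(t,v_t)-\mathcal G(0,v_t)=t\,\partial_t\mathcal G(0,v)+o(t)\qquad(t\to0),
\]
and so $\partial_t\mathcal G(0,v)=0$.

The hypersurface is smooth and minimal, so this derivative is the sum of the terms \eqref{firstvar}. Differentiating the condition on the center in Definition \ref{defneck} gives
\[
\frac d{dt}\Big|_{t=0}\int_{U_{j,t}}\exp_{p_j}^{-1}dA=|U_j|\bigl(\mathrm{Id}+O(\tau^2)\bigr)\dot p_j .
\]
The velocities $\dot p_j$ are arbitrary, so all the $\mm_j$ vanish.
\end{proof}

\subsection*{The main theorem and its converse}

The remaining statements refer to the original metric.

\begin{theorem}\label{thm}
Let $\Gamma$ be a compact connected boundary component of a smooth Riemannian manifold $\Mc^{n+1}$, $n\ge2$, with $H\ge0$ and $H\not\equiv0$. Let $\tau_N$ and $T$ be as in \eqref{tau}. There is a constant $C$, and for every large $N$ an FBMH $\Sigma_N$ diffeomorphic to $\Gamma$ with $N$ disjoint balls removed, such that the following hold as $N\to\infty$.
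\begin{enumerate}
\item[(i)] $\Sigma_N\to\Gamma$ as varifolds. It lies within distance $C\tau_N\log N$ of $\Gamma$ if $n=2$, and within distance $C\tau_N$ if $n\ge3$.
\item[(ii)] Dilate by $1/\tau_N$ about the center of any boundary component. Uniformly in the component, the result is asymptotic, smoothly on compact sets, to a half catenoid with waist radius in $[1/C,C]$. If $n\ge3$ the waist radius tends to $1$.
\item[(iii)] The area satisfies
\[
|\Gamma|-|\Sigma_N|\sim\frac{\log N}{8\pi N}\Bigl(\int_\Gamma H\Bigr)^2\quad(n=2),\qquad
|\Gamma|-|\Sigma_N|\sim\frac{n-1}n\,T\tau_N\int_\Gamma H\quad(n\ge3).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We take the hypersurfaces of Proposition \ref{balanced}, and work again in the rescaled metric. If $n\ge3$ we let $L\to\infty$ slowly with $N$. The part over $\{\rho\le L\}$ has area $O(NL^n)=o(|\Gamma|)$, and elsewhere the slope is $o(1)$. Together with $v<K\ell$ this gives (i). Propositions \ref{shape} and \ref{inactive} and elliptic regularity give (ii).

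For (iii) suppose first that $n\ge3$. Testing \eqref{weak} with $\max v-v$ gives
\[
\int_\Omega A\nabla v\cdot\nabla v+\int_\Omega f(\max v-v)=\omega N(T-c_1(R))+o(N).
\]
For fixed $t$, the region $\{\rho\le t\}$ contributes $\omega N(c_1(t)-c_1(R))+o(N)$ to the first integral. So $\int_{\{\rho>t\}}|\nabla v|^2$ and $\int_\Omega f(\max v-v)$ are both at most $CNt^{2-n}+o(N)$. Consequently
\[
F(\pp')-|\Gamma|=N\Ac_t(1)-\omega NT+O(Nt^{2-n})+o(N).
\]
Since $\Ac_t(1)\to\omega T/n$, this proves (iii) for $n\ge3$.

Now let $n=2$. We claim that
\begin{equation}\label{area2}
\tfrac\pi2(1-o(1))N\ell\le|\Gamma|-F(\pp')\le\tfrac\pi2(1+C\delta+o(1))N\ell .
\end{equation}
For the first inequality we test $F(\pp')$ with $w=c_1(\min(\rho,\tau^{-1/2}/\ell))$. It satisfies $\int|\nabla w|^2\le(\pi+o(1))N\ell$. It equals $(\frac12+o(1))\ell$ outside a vanishing fraction of $\Gamma$, so $\int fw=(\pi+o(1))N\ell$. The necks contribute $O(N)$, and the inequality follows.

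For the second inequality we exhibit one good configuration. By \cite[Theorem 2]{GiL}, applied to the measure $(H+\delta)dA$, for large $N$ there is a partition of $\Gamma$ into $N$ sets $Z_j$ of equal measure with $B_d(p_j)\subset Z_j\subset B_{d'}(p_j)$. Here $d$ and $d'$ are constant multiples of $\tau^{-1/2}$, with constants depending on $\delta$. In particular $\int_{Z_j}f\le2\pi(1+C\delta)$.

Let $u$ be the minimizer for these points, extended harmonically across the discs, and put $X:=\|\nabla u\|_{L^2(\Omega)}$. By the Poincar\'e and trace inequalities, replacing $u$ on each $Z_j$ by its average on $\partial B_d(p_j)$ changes $\int fu$ by $O(N^{1/2}X)$. By radial integration this average is at most
\[
h_j+(1+o(1))(\ell/4\pi)^{1/2}\|\nabla u\|_{L^2(B_d(p_j)\cap\Omega)} .
\]
So $\int fu\le(1+C\delta+o(1))(\pi N\ell)^{1/2}X+O(N)$. By maximality of $\pp'$,
\[
F(\pp')-|\Gamma|\ge(\tfrac12-\delta)X^2-\int fu-O(N).
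\]
Minimizing over $X$ proves \eqref{area2}. Finally we let $\delta\to0$ slowly with $N$, keeping $K,\theta,\kappa$ fixed. Multiplying \eqref{area2} by $\tau^2$ gives (iii).
\end{proof}

\begin{prop}[Necessity of mean convexity]\label{converse}
Let $\Gamma$ be any compact boundary component, and suppose that FBMH $\Sigma_i$ converge to $\Gamma$ as varifolds. Then the measures of $\partial\Sigma_i\cap\Gamma$ converge weakly to $H\,dA$. In particular $H\ge0$.
\end{prop}

\begin{proof}
Given $\phi\in C^\infty(\Gamma)$, extend $-\phi\,\partial_z$ to a vector field $Y$ supported in a collar of $\Gamma$. Then
\[
\int_{\partial\Sigma_i\cap\Gamma}\phi=\int_{\Sigma_i}\operatorname{div}_{\Sigma_i}Y\longrightarrow\int_\Gamma\operatorname{div}_\Gamma Y=\int_\Gamma H\phi .\qedhere
\]
\end{proof}

\subsection*{The Steklov eigenvalue}

\begin{proof}[Proof of Corollary \ref{corA}]
Put $t:=2N^{-1}\log N$. We must show that $\sigma^*(N)=8\pi-(8\pi+o(1))t$.

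For the lower bound we use Theorem \ref{thm} in $\B^3$. Here $\int H=8\pi$, so $|\partial\Sigma_N|=2|\Sigma_N|=8\pi-(8\pi+o(1))t$. It remains to see that $\sigma_1(\Sigma_N)=1$. This is a case of a recent theorem of Chodosh and Gianocca, as reported in \cite{CO}, but for large $N$ it can be checked directly as follows.

On $\Sigma_N$ the function $\phi:=(1-|x|^2)/2$ tends uniformly to zero and satisfies $\Delta\phi=-2$. On the boundary it vanishes and has conormal derivative $-1$. Integration by parts gives
\[
\int w^2|\nabla\phi|^2=2\int\phi\,(w^2-w\nabla w\cdot\nabla\phi),\qquad\int_{\partial\Sigma_N}w^2=2\int(w^2-w\nabla w\cdot\nabla\phi).
\]
Hence $\int_{\partial\Sigma_N}w^2=2\int_{\Sigma_N}w^2+o(1)\|w\|^2_{H^1}$. The three coordinate functions are Steklov eigenfunctions with eigenvalue $1$. So if $\sigma_1<1$ along a subsequence, there are five orthonormal eigenfunctions with eigenvalues at most $1$, and they are bounded in $H^1$.

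Restrict them to the graphical part and extend them across the discs. The extensions are bounded in $H^1(\Sph^2)$, so they subconverge weakly in $H^1$ and strongly in $L^2$. The necks carry no $L^2$ mass in the limit, by integration along meridians from the surrounding annuli. The limits span a five-dimensional space on which $\int_{\Sph^2}|\nabla w|^2\le2\int_{\Sph^2}w^2$. This is impossible, since the spectrum of $\Sph^2$ begins $0,2,2,2,6$.

For the upper bound we use logarithmic test functions, as in \cite{KS}, and keep track of the constant. By Koebe's theorem any surface in question is conformally the complement $\Omega$ of $N$ disjoint caps in $\Sph^2$. By Hersch's lemma we may assume that the coordinates $x_i$ have zero mean for the boundary measure. If $\phi=0$ on $\partial\Omega$, we test with $(1-\phi)x_i$ and sum over $i$ to get
\begin{equation}\label{hersch}
\sigma_1\cdot\mathrm{length}\le\int_\Omega\bigl(|\nabla\phi|^2+2(1-\phi)^2\bigr).
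\end{equation}
If the caps have total area at least $4\pi t$, take $\phi=0$. Otherwise at most $O(N/\log^3N)$ caps have radius greater than $r_0:=N^{-1}\log^2N$. For each of these, let $\phi_j$ rise logarithmically from $0$ to $1$ between its radius and twice its radius. For every other cap, let $\phi_j$ rise logarithmically between the distances $r_0$ and $N^{-1/2}/\log N$ from its center.

Put $\phi:=t\min_j\phi_j$. Then $\phi=t$ outside a set of area $o(1)$, and
\[
\int|\nabla\phi|^2\le(4\pi+o(1))\,t^2N/\log N=(8\pi+o(1))t .
\]
So the right side of \eqref{hersch} is at most $8\pi-16\pi t+8\pi t+o(t)$, as required.
\end{proof}

\end{document}
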